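\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
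\newcommand{\sh}[1]{\mathcal{#1}}

\begin{document}

\title[Classifying spaces for torsors and algebras with generators]{Classifying spaces for torsors and for algebras with generators on smooth affine varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a linear algebraic group over a field of characteristic $0$, and let $BG$ be the classifying space of Totaro and Morel--Voevodsky. We prove that for a smooth affine variety $X$, the motivic homotopy classes of maps $X\to BG$ are exactly the \'etale $G$-torsors on $X$ up to concordance. No isotropy or generic triviality is assumed. We then show that a form of a finite-dimensional algebra on $X$ can be generated by $r$ elements if and only if its classifying map lifts, in the motivic homotopy category, to the space of algebras with $r$ generators, provided the non-generating $r$-tuples have codimension at least $2$. For instance, every Azumaya algebra of degree at least $3$ over a polynomial ring in any number of variables is generated by two elements.
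\end{abstract}

\maketitle

\section{Introduction}

In topology, the classifying space of a group $G$ does two jobs \cite{Dold}. Homotopy classes of maps $X\to BG$ are the principal $G$-bundles on $X$, and a bundle admits a further structure exactly when its classifying map lifts, up to homotopy, to the space classifying that structure.

For a linear algebraic group $G$, Totaro \cite{Totaro} and Morel and Voevodsky \cite{MV} constructed $BG$ as a limit of quotients $(V-Z)/G$ of open subsets of representations. Shukla and Williams \cite{SW} showed that for the symmetric group, the finite stages $B(r;\A^n)$ represent \'etale algebras with $r$ generators. First, Reichstein and Williams \cite{FRW} extended this to spaces $B(r;A)$ for the forms of any finite-dimensional algebra $A$. Both papers bound the number of generators from below by obstructing a lift of the classifying map. For this one needs only that an algebraic object determines a homotopy class. The present paper proves the converse: on smooth affine varieties in characteristic $0$, the algebraic classifying spaces do both of the jobs of the topological ones.

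Call two torsors on $X$ \emph{concordant} if they are the fibres at $0$ and $1$ of a torsor on $X\times\A^1$. Our main result, Theorem \ref{thm:main}, says that for every linear algebraic group $G$ and every smooth affine $X$, concordance is an equivalence relation and
\[
\mathrm H^1_{\text{\'et}}(X,G)/\text{concordance}\;\overset{\cong}{\longrightarrow}\;[X,BG]_{\A^1}.
\]
The theorem also identifies the whole mapping space. Concordance cannot be replaced by isomorphism, because torsors on affine space need not be constant \cite{OS}.

For $G=\GL_n$ this is the theorem of Morel \cite{Morel}, as extended by Schlichting \cite{Schlichting} and by Asok, Hoyois and Wendt \cite{AHW1}. The last three authors also treated Nisnevich-locally trivial torsors under isotropic reductive groups \cite{AHW2}. Their method requires concordant torsors to be isomorphic, and this fails without isotropy \cite{BS}. For \'etale torsors the difficulty is present even for $\PGL_n$ over $\CC$, since the group that matters is the automorphism group of the torsor, and this is generically anisotropic for an Azumaya algebra whose generic fibre is a division algebra. Elmanto, Kulkarni and Wendt \cite{EKW} determined the sheaf of $\A^1$-connected components of $BG$ for reductive $G$, which settles the case of henselian local $X$. To our knowledge, it was not known in general that a motivic map from a smooth affine variety to $BG$ comes from a torsor.

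Our second result, Theorem \ref{thm:gen}, says that a form of $A$ on a smooth affine variety can be generated by $r$ elements if and only if its classifying map lifts to $B(r;A)$ in the motivic homotopy category. The only hypothesis is that the non-generating $r$-tuples have codimension at least $2$. It holds for \'etale algebras when $r\ge2$, and it cannot be dropped in general. So motivic homotopy theory detects every obstruction to generation, and in the bounds of \cite{FR,FRW} the dimension of $X$ may be replaced by that of any smooth affine variety of the same homotopy type. For example, Azumaya algebras of degree $n\ge3$ over $k[x_1,\dots,x_d]$ have two generators, where the general bound of \cite{FRW} is $\lfloor d/(n-1)\rfloor+2$.

Section \ref{sec:ext} shows that a homotopy extension property implies Nisnevich excision. Its plan, which is to linearize by a spray, approximate and glue, is that of Gromov's Oka principle \cite{Gromov}, and it uses Quillen's patching argument \cite{Quillen}.

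Section \ref{sec:fam} proves the extension property for certain auxiliary families over $\SL_N/G$. The passage from the generic point to an arbitrary point adapts an argument of Banecki \cite{Banecki}, which is related to that of Lindel \cite{Lindel}. The geometric presentation is of a kind used by Ojanguren and Panin \cite{OP}.

The main construction is made in Section \ref{sec:class}. The variety $\SL_N/G$ need not be rational or $\A^1$-connected, but we show that each homotopy in it factors through an affine modification to which Section \ref{sec:fam} applies. The classification of torsors follows.

Section \ref{sec:sections} proves that the space of sections of an associated bundle depends only on the concordance class of the torsor. Section \ref{sec:gen} applies this to generators, and gives an example showing that the hypotheses are needed.

\subsection{Notation and other preliminaries}
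\begin{itemize}
\item $k$ is a field of characteristic $0$. Rings are commutative $k$-algebras. \emph{Smooth} means smooth and of finite type over $k$, unless another base is named.
\item Reductive $k$-groups need not be connected. Torsors are taken in the \'etale topology. $BG$ is the presheaf of groupoids of $G$-torsors. It is motivically equivalent to the geometric classifying space \cite[\S4.2]{MV}.
\item $\sh H(k)$ is the motivic homotopy category, with morphism sets $[-,-]_{\A^1}$.
\item $\Delta^n\cong\A^n$ is the algebraic simplex, and $\Sing F(X)$ is the realization of $F(X\times\Delta^\bullet)$. A presheaf $F$ is \emph{$\A^1$-naive} if $\Sing F(X)$ is equivalent, by the canonical map, to the motivic mapping space from $X$ to $F$ for all smooth affine $X$. In that case $\pi_0\Sing F(X)=[X,F]_{\A^1}$.
\end{itemize}

A \emph{Nisnevich square} $(R\to R',f)$ consists of an \'etale ring map and an element $f\in R$ such that $R/f\cong R'/f$. If $f$ is not a zero divisor, then for all $M$,
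\begin{equation}\label{eq:nis}
R/f^M\cong R'/f^M,\qquad R'_f=R_f+f^MR',\qquad R=R_f\times_{R'_f}R'.
\end{equation}
A presheaf of spaces on smooth affine schemes \emph{satisfies excision} if it sends $\emptyset$ to a contractible space, and the square formed by $R,R_f,R',R'_f$ to a homotopy cartesian square. Excision is equivalent to Nisnevich descent on affine schemes \cite[Proposition 2.3.2, Theorem 3.2.5]{AHW1}. A presheaf $F$ is $\A^1$-naive if and only if $\Sing F$ satisfies excision \cite[Proposition 2.1.3]{AHW2}.

\section{Extension of homotopies}\label{sec:ext}

In this section $S$ is an affine $k$-scheme of finite type, and $Y$ is an integral affine $S$-scheme of finite type. The letters $X$ and $X'$ denote affine $S$-schemes of finite type. Maps to $Y$ are $S$-morphisms, and $Y(R)$ and $\Sing Y(X)$ are understood accordingly.

\begin{lemma}\label{lem:clear}
Let $f\in R$ be a nonzerodivisor, let $w=(w_1,\dots,w_m)$ be variables, and let $F\in Y(R_f[w])$ satisfy $F(0)\in Y(R)$. For all large $M$, the point $F(f^Mw)$ lies in $Y(R[w])$ and is congruent to $F(0)$ modulo $f$.
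\end{lemma}
\begin{proof}
Embed $Y$ in an affine space. The substitution multiplies each nonconstant term of each coordinate of $F$ by a positive power of $f^M$.
\end{proof}

\begin{definition}
A \emph{homotopy on $X$} is a map $H:X\times\A^1\to Y$. It \emph{starts at} $H_0=H(-,0)$. It is \emph{extendable} if, for every closed immersion $X\subset X'$ and every extension $a:X'\to Y$ of $H_0$, there is a homotopy on $X'$ that starts at $a$ and restricts to $H$. We say that $Y$ has the \emph{homotopy extension property over $S$} if every homotopy on $X$ is extendable whenever $X$ is smooth over $k$.

A \emph{spray} is a map $s:Y\times\A^m\times\A^1\to Y$ such that $s(y,p,0)=y$.
\end{definition}

\begin{lemma}\label{lem:spray}
A homotopy $H$ is extendable if and only if $H(x,t)=s(H_0(x),p(x),t)$ for some spray $s$ and some $p:X\to\A^m$. It suffices to test extendability with $X'=Y\times\A^m$. Any pullback of an extendable homotopy is extendable.
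\end{lemma}
\begin{proof}
Choose a closed immersion $p:X\to\A^m$ and embed $X$ in $Y\times\A^m$ by $(H_0,p)$. An extension of $H$ starting at the projection is a spray of the required kind. Conversely, given $s$ and $p$, extend $p$ to $X'$ and take $s(a,p,t)$. The formula is preserved by pullback.
\end{proof}

\subsection{Patching}

The \emph{translate} of $H$ is the homotopy $((x,t),\tau)\mapsto H(x,t+\tau)$ on $X\times\A^1$.

\begin{proposition}\label{pr:patch}
Let $H$ be a homotopy on a reduced scheme $X$. Suppose $X$ is covered by principal open subschemes $X_f$ such that the translate of $H|_{X_f}$ is extendable. Then $H$ is extendable.
\end{proposition}
\begin{proof}
Over $X_f$, write $H(x,t+\tau)=s(H(x,t),p(x,t)/f^e,\tau)$ with $p$ regular on $X\times\A^1$. Introduce a coordinate $z$. By Lemma \ref{lem:clear}, for large $M$ the formula $s'(y,(p,z),\tau)=s(y,p/z^e,z^M\tau)$ defines a spray, equal to $y$ when $z=0$. The identity
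\[ s'\bigl(H(x,t),(p,f),\tau\bigr)=H(x,t+f^M\tau) \]
holds where $f\ne0$ and where $f=0$. Since $X$ is reduced, it holds everywhere.

We therefore have functions $f_1,\dots,f_l$ generating the unit ideal, sprays $s_j$, and tuples of functions $p_j$ on $X\times\A^1$, such that $s_j(H(x,t),p_j(x,t),\tau)=H(x,t+f_j\tau)$. Write $1=\sum c_jf_j$ and put $b_j=\sum_{i\le j}c_if_i$. Given $X'$ and $a$, extend $b_j$ and $c_j$ to $X'$, extend $p_j$ to $X'\times\A^1$, and define
\[ H^0(x,t)=a(x),\qquad H^j(x,t)=s_j\bigl(H^{j-1}(x,t),\,p_j(x,b_{j-1}t),\,c_jt\bigr). \]
Each $H^j$ starts at $a$ and restricts on $X$ to $H(x,b_jt)$. So $H^l$ extends $H$.
\end{proof}

\subsection{Polyhedra}

A reduced closed subscheme $Z\subset\A^n_k$ is a \emph{star} if, in suitable affine coordinates, it is a nonempty union of coordinate subspaces. It is a \emph{polyhedron} if each of its points has a neighbourhood in $Z$ lying in a star contained in $Z$. For a star $Z$, a function on $X\times Z$ is the same thing as a compatible family of functions on the products of $X$ with the subspaces, as one sees by looking at monomials.

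\begin{lemma}\label{lem:kan}
Suppose $Y$ has the homotopy extension property over $S$, and let $X$ be smooth.
\begin{enumerate}
\item If $Z\subset\A^n$ is a star, every map $X\times Z\to Y$ extends to $X\times\A^n$.
\item If $Z$ is a polyhedron, every homotopy on $X\times Z$ is extendable.
\item $\Sing Y(X)$ is a Kan complex, and evaluation at $0$ and $1$ is a Kan fibration $\Sing Y(X\times\A^1)\to\Sing Y(X)^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We use induction on $n$, for all $X$ at once. Write $Z=(Z'\times0)\cup(Z''\times\A^1)$, where $Z''\subset Z'\subset\A^{n-1}$, $Z'$ is a star, and $Z''$ is a star or empty. The restriction of the map to $X\times Z''\times\A^1$ is a homotopy. By the induction hypothesis for $X\times\A^1$, it is pulled back from a homotopy on $X\times\A^{n-1}$, unless $Z''$ is empty. In either case it is extendable. Hence the map extends to $X\times Z'\times\A^1$, and then by induction to $X\times\A^n$.

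(2) By (1), the homotopy is locally on $Z$ pulled back from one on $X\times\A^n$. The translate of the latter is a homotopy on a smooth scheme. Proposition \ref{pr:patch} applies.

(3) A horn $\Lambda\subset\Delta^n$ is a star with origin at its distinguished vertex, so (1) gives the first claim. For the second, we must extend a map $h:X\times Z\to Y$ to $X\times\Delta^n\times\A^1$, where $Z$ is the polyhedron $(\Lambda\times\A^1)\cup(\Delta^n\times\{0,1\})$. The homotopy $h(x,tv,\tau)$ starts at $h(x,0,\tau)$, which extends. By (2), so does its value at $t=1$.
\end{proof}

\subsection{Excision}

\begin{proposition}\label{pr:excision}
If $Y$ has the homotopy extension property over $S$, then $\Sing Y$ satisfies excision on smooth affine schemes equipped with a map to $S$.
\end{proposition}
\begin{proof}
Let $(R\to R',f)$ be a Nisnevich square. Treating the components of $\Spec R$ separately, we may assume that $R$ is a domain and $f\neq0$. For an affine $k$-scheme $Z$, write $R[Z]=R\otimes\OO(Z)$ and $\sh Y(Z)=Y(R[Z])$. Let $\sh P(Z)$ be the set of triples
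\[ (a,H,b)\in Y(R_f[Z])\times Y(R'_f[Z][t])\times Y(R'[Z]) \]
such that $H(0)=a$ and $H(1)=b$ over $R'_f$. By \eqref{eq:nis}, $\sh Y(Z)$ is the subset where $H$ is constant. By Lemma \ref{lem:kan}(3), $\sh P(\Delta^\bullet)$ is a Kan complex, and is the homotopy pullback of $\Sing Y(R_f)$ and $\Sing Y(R')$ over $\Sing Y(R'_f)$. It therefore suffices to show that each map of simplicial pairs
\[ \xi:(\Delta^n,\partial\Delta^n)\to(\sh P(\Delta^\bullet),\sh Y(\Delta^\bullet)) \]
is homotopic, after realization and through maps of pairs, to a map into $\sh Y(\Delta^\bullet)$.

We first attach a collar. Let $Z$ be the polyhedron $(\Delta^n\times1)\cup(\partial\Delta^n\times\A^1)$, let $\phi$ be its last coordinate, and let $Z_0=\partial\Delta^n\times0$. Pull $\xi\in\sh P(\Delta^n)$ back to $(a,H,b)\in\sh P(Z)$. The simplicial disc $(\Delta^n\times1)\cup(\partial\Delta^n\times\Delta^1)$ maps to $\Sing Z(k)$, its boundary goes to $\Sing Z_0(k)$, and its composite to $\sh P(\Delta^\bullet)$ is the collapse of the collar followed by $\xi$. So it is enough to deform $(a,H,b)$ into $\sh Y(Z)$ by $\A^1$-homotopies that are constant on $Z_0$.

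On one part of $Z$ we have $\phi=1$, and on the other $H$ is constant. Hence $H(t)=H(\phi t)$. By Lemmas \ref{lem:kan}(2) and \ref{lem:spray}, it follows that
\[ H(t)=s(a,p,\phi t) \]
for a spray $s$ and some $p\in R'_f[Z]^m$. Since $s(a,p,\phi)=b$, Lemma \ref{lem:clear} gives $M$ such that $s(a,p+f^Mw,\phi)\in Y(R'[Z][w])$. By \eqref{eq:nis}, there is $w_0\in R'[Z]^m$ such that $p+f^Mw_0$ comes from some $p_1\in R_f[Z]^m$. The first homotopy, with parameter $\lambda$, is
\[ \bigl(a,\ s(a,p+\lambda f^Mw_0,\phi t),\ s(a,p+\lambda f^Mw_0,\phi)\bigr). \]
It ends at a triple $(a,K,b')$ in which $K=s(a,p_1,\phi t)$ is defined over $R_f$. The second homotopy is $\bigl(K(\lambda),\,K(\lambda+(1-\lambda)t),\,b'\bigr)$, and it ends in $\sh Y(Z)$. Both are constant where $\phi=0$.
\end{proof}

\section{Families over a homogeneous space}\label{sec:fam}

In this section $\Gamma=\SL_N$, the subgroup $G\subset\Gamma$ is reductive, and $S=\Gamma/G$. This is a smooth connected affine variety.

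\begin{definition}\label{def:dom}
An $S$-scheme $Y$ is \emph{dominable} if
\begin{enumerate}
\item it is smooth and affine over $S$, with nonempty geometrically connected fibres, and
\item each point of $Y$ has a Zariski neighbourhood whose inclusion factors through an $S$-morphism $\rho:\A^n_{S_0}\to Y$, for some $n$ and some open $S_0\subset S$.
\end{enumerate}
It is \emph{equivariant} if it carries an action of $\Gamma$ covering the action on $S$.
\end{definition}

We will show that equivariant dominable schemes have the homotopy extension property over $S$, and give a criterion for dominability.

\subsection{A neighbourhood of the diagonal}

\begin{lemma}\label{lem:mu}
Let $Y$ be dominable. There are an open neighbourhood $\Omega$ of the diagonal in $Y\times_SY$ and a map $\mu:\Omega\times_SY\to Y$ such that
\[ \mu(y,y',y)=y',\qquad \mu(y,y,z)=z. \]
\end{lemma}
\begin{proof}
Let $I$ be the ideal of the diagonal, and let $R$ be the localization of the domain $\OO(Y\times_SY)$ at $1+I$. We also write $I$ for $IR$, and $y,y'\in Y(R)$ for the two projections.

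Consider a nonempty open $Y_f$ whose inclusion is $\rho\circ\sigma$, with $\rho$ as in Definition \ref{def:dom} and $\sigma\in\OO(Y_f)^n$. After replacing $f$ by a power, $f\sigma$ is regular, and by Lemma \ref{lem:clear} so is the map
\[ s:Y\times\A^n\to Y,\qquad s(y,v)=\rho(\sigma(y)+f(y)v). \]
It satisfies $s(y,0)=y$. Put $F=f(y)^2f(y')$ and $V=f(y)f(y')(\sigma(y')-\sigma(y))$. The entries of $V$ lie in $I$, and $s(y,V/F)=y'$.

\emph{Claim.} Let $g=ef(y')^3+g'$ in $R$, and let $a\in Y(R)$ be congruent to $y'$ modulo $gI$. Then there is a tuple $v$ with entries in $I$ such that $s(a,v)$ is congruent to $y'$ modulo $g'I$.

If $g=0$, take $v=0$. Otherwise, substituting $(a,y')$ for $(y,y')$ defines an endomorphism $*$ of $R$ that sends $I$ into $gI$. Thus $F^*=f(y')^3-gi$ with $i\in I$. Put $c=e/(1-ei)$ and $v=cV^*/g$. Then $v$ has entries in $I$, and
\[ g-cF^*=g'/(1-ei). \]
For $\chi\in\OO(Y)$, expand $\chi(s(y,\lambda V))-\chi(y')=\sum_lP_l\lambda^l$, where $P_l\in I^l$. This polynomial vanishes at $\lambda=1/F$. So it equals $(1-\lambda F)\sum_jQ_j\lambda^j$, where
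\[ Q_j=\sum_{l\le j}P_lF^{j-l}=-\sum_{l>j}P_lF^{j-l}\in R\cap I^{j+1}R_F. \]
The modules $I^l/I^{l+1}$ are projective over the domain $\OO(Y)$, in which $F$ becomes $f^3\ne0$. Hence $F$ is not a zero divisor modulo $I^{j+1}$, and $Q_j\in I^{j+1}$. Applying $*$ and setting $\lambda=c/g$, we obtain
\[ \chi(s(a,v))-\chi(y')=(g-cF^*)\sum_jc^j\,Q_j^*/g^{j+1}\in g'I. \]
This proves the claim.

Cover $Y$ by such opens $Y_{f_1},\dots,Y_{f_l}$, with maps $s_1,\dots,s_l$, and write $1=\sum e_jf_j(y')^3$. Start from $a=y$ and $g=1$, and apply the claim $l$ times, removing one summand each time. We obtain tuples $v_j$ with entries in $I$ such that the map
\[ z\mapsto s_l(\cdots s_2(s_1(z,v_1),v_2)\cdots,v_l) \]
sends $y$ to $y'$. It is the identity modulo $I$. Take it to be $\mu$, with $\Omega$ a neighbourhood of the diagonal on which the $v_j$ are regular.
\end{proof}

Call a homotopy \emph{parametrized} if it is pulled back, along an $S$-morphism, from a homotopy on a principal open subscheme of some $\A^m_S$. The translate of a parametrized homotopy is parametrized.

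\begin{corollary}\label{cor:param}
A parametrized homotopy in a dominable scheme $Y$ is extendable.
\end{corollary}
\begin{proof}
By Lemma \ref{lem:spray}, it suffices to treat a homotopy $H$ on a nonempty principal open $X\subset\A^m_S$, with $X'$ integral. Extend the coordinates of $X$ to a map $r:X'\to\A^m_S$. The conditions $r(x)\in X$ and $(H_0(r(x)),a(x))\in\Omega$ define an open neighbourhood of $X$ in $X'$. It contains $X'_h$ for some $h$ with $h|_X=1$. On $X'_h$, the homotopy
\[ \mu\bigl(H_0(r(x)),\,a(x),\,H(r(x),h^Mt)\bigr) \]
starts at $a$ and restricts to $H$. For large $M$ it extends to $X'$, by Lemma \ref{lem:clear}.
\end{proof}

\subsection{Homotopies over a field}

\begin{lemma}\label{lem:field}
Let $K_0\supset k$ be a field, let $Y$ be an affine $K_0$-scheme of finite type, and let $\rho:\A^n_{K_0}\to Y$ be a morphism. Let $P\in K_0[z]$ be irreducible, and put $A=K_0[z]_{(P)}$ and $K=A/P$. Suppose $H\in Y(K[t])$ equals $\rho(u)$ for some $u\in K(t)^n$. Then $H$ lifts to $Y(A[t])$.
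\end{lemma}
\begin{proof}
By Lemma \ref{lem:clear}, there is a nonzero $f\in K[t]$ such that $fu$ is polynomial and
\begin{equation}\label{eq:polar}
\rho(u+fw)\in Y(K[t,w]).
\end{equation}
After translating $t$ by an element of $k$ and rescaling $f$, we may assume $f(0)=1$.

Let $L$ be a splitting field of $P$, with roots $\theta_1,\dots,\theta_d$. Write $f_i$ and $u_i$ for the images of $f$ and $u$ under $z\mapsto\theta_i$. Let $\epsilon_i\in L[z]$ be the polynomial of degree less than $d$ such that $\epsilon_i(\theta_j)=\delta_{ij}$. Put $A_L=A\otimes_{K_0}L$ and
\[ g_i=f_i(\epsilon_it)\in A_L[t],\qquad g=g_1\cdots g_d\in A[t]. \]

For $i\ne j$, the elements $g_i$ and $g_j$ are comaximal. Indeed, modulo each maximal ideal $(z-\theta_l)$ of $A_L$, one of them equals $1$. Over $L(z)$ they have no common root, because the roots of $f_i$ and $f_j$ are nonzero and algebraic over $L$, while $\epsilon_i/\epsilon_j$ is not constant.

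So there is a tuple $v$, unique modulo $g^2$, such that $v\equiv g\,u_i(\epsilon_it)\pmod{g_i^2}$ for all $i$. Its class is Galois invariant, so we may take $v\in A[t]^n$. Modulo $P$, the element $g$ becomes $f$, and $v$ becomes congruent to $fu$ modulo $f^2$. After adding a multiple of $g^2$, we may assume that $v$ reduces to $fu$.

Consider $\rho(v/g)\in Y(A[t]_g)$. At a prime of $A_L[t]$ containing $g_i$, we have $v/g=u_i(\epsilon_it)+g_iw$ with $w$ regular. By \eqref{eq:polar}, $\rho(v/g)$ is regular at that prime. Hence it lies in $Y(A[t])$, and it reduces to $H$.
\end{proof}

\subsection{A presentation lemma}

Given $a:X\to S$, write $\tilde X$ for $\Gamma\times X$, made into an $S$-scheme by $(\gamma,x)\mapsto\gamma a(x)$. The next lemma is a variant of standard constructions from work on the Grothendieck--Serre conjecture; see \cite{OP,Ces}.

\begin{lemma}\label{lem:pres}
Let $X$ be a smooth connected affine variety with a map $a:X\to S$. Let $f\ne0$ be a function on $X$ vanishing at a closed point $x$, and put $A=\OO_{X,x}$. There exist
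\begin{enumerate}
\item a local ring $B$ of some $\A^m_S$, with a surjection $B\to A$ of $\OO(S)$-algebras;
\item a Nisnevich square $(B[z]\to C,g)$ in which $g$ is monic;
\item an $S$-morphism $\beta:\Spec C\to\tilde X$ such that $\beta^*(f)C=gC$;
\item a $B$-algebra map $\delta:C\to A$ that carries $\beta$ to the canonical map $\Spec A\to\{1\}\times X$.
\end{enumerate}
\end{lemma}
\begin{proof}
Embed $X$ in some $\A^m_S$, and let $B$ be the local ring at $x$. Let $d=\dim X$. By Gabber's presentation theorem \cite[Theorem 3.1.1]{CTHK}, there are a neighbourhood $X_0$ of $x$, an open $O\subset\A^{d-1}$, and a smooth map $X_0\to O$ whose restriction to $\{f=0\}$ is finite. Extend $\Spec A\to O$ to $\Spec B$. Then $X_0\times_O\Spec B$ is a smooth curve over $B$ with a diagonal $A$-point $\delta$. The union $Z_0$ of $\delta$ and $\{f=0\}$ is finite over $B$. Let $\Lambda$ be the semilocal ring of the curve at the closed points of $Z_0$.

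There are two maps $a_1,a_2:\Spec\Lambda\to S$, through $X$ and through $\Spec B$, and they agree on $\delta$. Let $I\subset\Gamma_\Lambda$ be the subscheme $\{\gamma:\gamma a_1=a_2\}$, and let $\bar I$ be its closure in $\PP(\Mat_N\oplus k)_\Lambda$. \'Etale locally on $\Lambda$, the pair $(I,\bar I)$ is a two-sided translate of $(G,\bar G)$. So $I$ is smooth over $\Lambda$ and dense in each fibre of $\bar I$. It contains the point $1$ over $\delta$.

By Bertini's theorem, in each closed fibre we may choose $\dim G$ hyperplanes whose intersection meets $I$ transversally and misses $\bar I-I$. At the closed point of $\delta$, we choose them through $1$. Lift them to $\Lambda$ so that they contain $1$ over all of $\delta$. Their intersection with $\bar I$ is proper over $\Lambda$. Along the closed fibres it lies in $I$ and is \'etale, so the same holds everywhere. It is thus a finite \'etale scheme $\Spec\Lambda'$. The point $\delta$ lifts to it, and the inclusion in $I$ gives an $S$-morphism $\beta:\Spec\Lambda'\to\tilde X$ satisfying (4).

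Let $Z\subset\Spec\Lambda'$ be the preimage of $Z_0$. It is finite over $B$ and contains all the closed points. Let $\kappa$ be the residue field of $B$. The first infinitesimal neighbourhood of $Z_\kappa$ in $\Spec(\Lambda'\otimes_B\kappa)$ is a finite subscheme of a smooth curve over an infinite perfect field, so it embeds in $\A^1_\kappa$. Lift such an embedding to $z\in\Lambda'$. Then $z:\Spec\Lambda'\to\A^1_B$ is essentially \'etale, and by Nakayama's lemma it embeds $Z$.

In particular, $D=\{f=0\}$ maps isomorphically onto a closed subscheme $D'\subset\A^1_B$. It is open and closed in $z^{-1}(D')$. Its complement there contains no closed point, since $z$ is injective on $Z$. So $z^{-1}(D')=D$. Finally, $D$ is a divisor in a smooth curve and is finite over $B$, so it is flat over $B$. Hence $D'$ is defined by a monic polynomial $g$. Spreading out $\Lambda'$ to an \'etale $B[z]$-algebra gives $C$.
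\end{proof}

\subsection{Dominable families}

\begin{proposition}\label{pr:engine}
An equivariant dominable $S$-scheme $Y$ has the homotopy extension property over $S$.
\end{proposition}
\begin{proof}
Let $H$ be a homotopy on a smooth connected $X$, with structure map $a:X\to S$. By Proposition \ref{pr:patch} and Corollary \ref{cor:param}, it suffices to show that $H$ is parametrized near each closed point. Define a homotopy on $\tilde X$ by $\tilde H(\gamma,x,t)=\gamma H(x,t)$.

\emph{The generic point.} The field $K=k(\tilde X)$ is a simple algebraic extension of a purely transcendental extension $K_0$ of $k(S)$. By dominability, the $K(t)$-point $\tilde H$ lifts along a map $\rho:\A^n_{k(S)}\to Y$. The ring $A$ of Lemma \ref{lem:field} is here a local ring of an affine space over $S$. So that lemma shows that $\tilde H$ is parametrized on a dense open subset of $\tilde X$. Since $\Gamma(k)$ is dense in $\Gamma$, we may translate this subset so that it meets $\{1\}\times X$. Thus
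\[ H(x,t)=F(a(x),u(x),t) \]
on a dense open subset of $X$, where $F$ is a homotopy on a principal open $\{q\neq0\}\subset S\times\A^m$. By adjoining a common denominator of $u$ as a further coordinate, we may assume that $u$ is regular on $X$. The identity then holds on $X_f$, where $f=q(a,u)\ne0$.

Let $r:\GL_N\to\Gamma$ be the retraction that divides the first column by the determinant. For $(\xi,h,p)\in S\times\Mat_N\times\A^m$, put
\[ \tilde F=r(h)\,F(r(h)^{-1}\xi,p,t),\qquad \tilde q=\det(h)^j\,q(r(h)^{-1}\xi,p), \]
with $j$ so large that $\tilde q$ is regular and divisible by $\det h$. Then $\tilde F$ is a homotopy on $\{\tilde q\ne0\}$. With $\tilde u(\gamma,x)=(\gamma,u(x))$, and omitting the $S$-coordinate from the notation, we have $\tilde q(\tilde u)=f$, and $\tilde H=\tilde F(\tilde u,t)$ on all of $\tilde X_f$.

\emph{A closed point $x$ with $f(x)=0$.} Apply Lemma \ref{lem:pres}, and put $v=\beta^*\tilde u$. Then $\tilde q(v)C=gC$. Choose finitely many generators $\chi$ of $\OO(Y)$, and write $\chi\circ\tilde F=P_\chi/\tilde q^{\,e}$ with $e\ge1$ and $P_\chi$ regular. By \eqref{eq:nis}, we can write $v=v_0+g^ew_0$, where $v_0$ has entries in $B[z]$ and $w_0$ has entries in $C$. For a tuple of variables $w$, we have the congruences
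\[ \tilde q(v_0+g^ew)\equiv\tilde q(v),\qquad P_\chi(v_0+g^ew,t)\equiv\tilde q(v)^e\,\chi(\beta^*\tilde H)\pmod{g^e}. \]
The left sides are thus divisible by $g$ and by $g^e$ respectively, first in $C[w,t]$ and then, by \eqref{eq:nis}, in $B[z,w,t]$. Put $q'=\tilde q(v_0+g^ew)/g$. It follows that
\[ F'(w,t)=\tilde F(v_0+g^ew,t)\in Y\bigl(B[z,w]_{q'}[t]\bigr). \]
The element $q'(w_0)$ is a unit of $C$, and $F'(w_0,t)=\beta^*\tilde H$. Applying $\delta$, we see that $H$ is a pullback of $F'$ over $\OO_{X,x}$. As $B[z,w]_{q'}$ is a localization of a polynomial ring over $\OO(S)$, this shows that $H$ is parametrized near $x$.
\end{proof}

\begin{proposition}\label{pr:criterion}
Let $Y$ be equivariant, smooth and affine over $S$. Suppose $Y$ has an open subscheme $Y^\circ\cong\A^n_S$ that is dense in every fibre and contains $Y_f$ for some nonzero $\Gamma$-invariant function $f$. Then $Y$ is dominable.
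\end{proposition}
\begin{proof}
Only condition (2) of Definition \ref{def:dom} needs proof, and only at a closed point $y$ where $f(y)=0$. Apply Lemma \ref{lem:pres} with $X=Y$. Composing $\beta$ with the action $\tilde Y\to Y$ gives $b\in Y(C)$ such that $f(b)C=gC$. Over $C_g$, this is a point $u\in C_g^n$ of $Y^\circ$.

By Lemma \ref{lem:clear}, the point $u+g^Mw$ lies in $Y(C[w])$ for large $M$. Write $u=u_0+g^Mw_0$ with $u_0\in B[z]_g^n$ and $w_0\in C^n$. The point $u_0+g^Mw$ is defined over both $B[z]_g[w]$ and $C[w]$. By \eqref{eq:nis}, it gives a map $F:\A^{1+n}_B\to Y$, with coordinates $(z,w)$. The point $b$ factors through $F$. Applying $\delta$, so does $\Spec\OO_{Y,y}\to Y$.

Since $g$ is monic, there is $c\in k$ such that $g(c)$ is a unit. At $z=c$ and $w=-u_0(c)/g(c)^M$, the value of $F$ is the zero section of $Y^\circ$. Take new affine coordinates $v$ on $\A^{1+n}_B$ with this point as origin. Now $F$ is defined over a principal open $\{q\ne0\}\subset\A^m_S$, where $q$ is a unit of $B$, and $F(0)$ is defined over all of $\A^m_S$. By Lemma \ref{lem:clear}, $F(q^{M'}v)$ is a map $\A^{m+1+n}_S\to Y$ for large $M'$. The inclusion of a neighbourhood of $y$ factors through it.
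\end{proof}

\section{Classifying spaces}\label{sec:class}

We need two known theorems about torsors.

\begin{theorem}\label{thm:known}\leavevmode
\begin{enumerate}
\item \textup{(Raghunathan--Ramanathan \cite{RR}; see also \cite{Gille}.)} Over a field $K$ of characteristic $0$, every torsor on $\A^1_K$ under a reductive $K$-group is pulled back from $K$.
\item \textup{(Fedorov--Panin \cite{FP}.)} Over a regular local ring containing an infinite field, every generically trivial torsor under a reductive group scheme with connected fibres is trivial.
\end{enumerate}
\end{theorem}

Part (1) is usually stated for connected groups. The general case follows by twisting so that the fibre at $0$ is trivial, since finite \'etale covers of $\A^1_K$ are constant.

\subsection{The germ of a homotopy in $\SL_N/G$}

We keep the notation $\Gamma$, $G$, $S$ of Section \ref{sec:fam}. From now on $S$ also serves as a target of homotopies, over the base $\Spec k$.

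\begin{lemma}\label{lem:germ}
Let $X$ be a smooth connected affine variety, and let $H:X\times\A^1\to S$ be a morphism. Let $R$ be the localization of $\OO(X)[t]$ at $1+(t)$. There is $\gamma\in\Gamma(R)$ such that $\gamma\equiv1\pmod t$ and $H=\gamma H_0$.
\end{lemma}
\begin{proof}
The scheme $\{\gamma:\gamma H_0=H\}$ is a torsor on $X\times\A^1$ under the stabilizer $\sh G$ of $H_0$, and it has the section $1$ along $t=0$. Its quotient by $\sh G^0$ is finite \'etale over $X\times\A^1$, and so is pulled back from $X$. The torsor therefore reduces to a $\sh G^0$-torsor that is trivial along $t=0$. By the two parts of Theorem \ref{thm:known}, this is generically trivial and then Zariski locally trivial. So there are nonzero $F_1,\dots,F_l\in\OO(X)[t]$ generating the unit ideal, and $\gamma_j\in\Gamma(\OO(X)[t]_{F_j})$ such that $H=\gamma_jH_0$.

For $M\geq 1$, we have $F_j(t+F_j(t)^M\tau)=F_j(t)\,n_j$, where $n_j\equiv1\pmod{\tau F_j(t)^{M-1}}$. It follows that for large $M$, the matrix
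\[ \theta_j(t,\tau)=\gamma_j(t+F_j(t)^M\tau)\,\gamma_j(t)^{-1} \]
has only powers of $n_j$ as denominators. Replace $F_j$ by $F_j^M$. Then $\theta_j$ is regular in a neighbourhood of $\tau=0$, and
\[ \theta_j(t,0)=1,\qquad \theta_j(t,\tau)H(t)=H(t+F_j(t)\tau). \]

We construct $t_0=0,t_1,\dots,t_l$ and $\tau_1,\dots,\tau_l$ in $tR$ such that
\[ t_j=t_{j-1}+F_j(t_{j-1})\tau_j,\qquad t-t_j\in t\cdot\bigl(F_{j+1}(t),\dots,F_l(t)\bigr). \]
Suppose $t-t_{j-1}=tg$, where $g=eF_j(t)+g'$ and $g'$ lies in the ideal generated by the later $F_i(t)$. Then $F_j(t)=F_j(t_{j-1})+tgc$ for some $c\in R$, so that $g(1-tec)=eF_j(t_{j-1})+g'$. Taking $\tau_j=te/(1-tec)$ gives $t-t_j=tg'/(1-tec)$, as required.

At the end $t_l=t$, and we take $\gamma=\theta_l(t_{l-1},\tau_l)\cdots\theta_1(t_0,\tau_1)$.
\end{proof}

\subsection{An affine modification}

There is a morphism $\rho:\A^l\to\Gamma$ with $\rho(0)=1$ that has a section on a Zariski neighbourhood of $1$, sending $1$ to $0$. To obtain one, factor a matrix near $1$ into elementary matrices by Gaussian elimination and Whitehead's lemma, and translate the parameters. So in the situation of Lemma \ref{lem:germ}, there are $f\in\OO(X)[t]$ and $u\in\OO(X)[t]^l$ such that
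\begin{equation}\label{eq:germ}
f|_{t=0}=1,\qquad u|_{t=0}=0,\qquad H=\rho(u/f)\,H_0\ \text{ where }f\neq0.
\end{equation}
We now make an affine modification, in the sense of \cite{KZ}, on which this formula has no poles.

\begin{construction}\label{con:mod}
Choose a closed immersion $\iota:X\times\A^1\to\A^n$. Let
\[ E=S\times\Mat_N\times\A^l\times\A^n\times\A^1, \]
with coordinates $(\xi,h,v,p,\pi)$. The group $\Gamma$ acts on $\xi$ and $h$ from the left, and trivially on the other coordinates. Let $W\subset E$ be the image of the closed immersion
\[ \Gamma\times X\times\A^1\to E,\qquad(\gamma,x,t)\mapsto\bigl(\gamma H_0(x),\,\gamma,\,u(x,t),\,\iota(x,t),\,f(x,t)\bigr), \]
and let $L=\{h=0,\,v=0,\,p=0\}$. These are disjoint $\Gamma$-stable subschemes, smooth over $S$. Let $J$ be the ideal of their union.

The matrix $h\rho(\det(h)v)h^{-1}$ is polynomial in $(h,v)$, because $\rho(0)=1$, and it has determinant $1$. So there is a morphism
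\[ \Psi:E_\pi\to S,\qquad\Psi=h\,\rho(\det(h)v/\pi)\,h^{-1}\cdot\xi. \]
It restricts to $\gamma H(x,t)$ on $W_\pi$ and to $\xi$ on $L_\pi$, and both restrictions extend over $\pi=0$. The coordinates of $\Psi$ therefore lie in $\OO(E)+\pi^{-M}J$ for some $M\ge2$. Define
\[ Y=\Spec\OO(E)[\pi^{-M}J]. \]
This is an equivariant $S$-scheme by means of the coordinate $\xi$. We have $Y_\pi=E_\pi$, the map $\Psi$ extends to $Y$, and the inclusion $W\to E$ lifts to $Y$.
\end{construction}

\begin{lemma}\label{lem:moddom}
The $S$-scheme $Y$ of Construction \ref{con:mod} is dominable.
\end{lemma}
\begin{proof}
Over the complement of $W\cup L$, the scheme $Y$ coincides with $E_\pi$. Near a point of $W\cup L$, choose generators $P_1,\dots,P_c$ of $J$ whose differentials relative to $S$ are independent. Over that neighbourhood, consider the subscheme $Y'\subset E\times\A^c$ defined by $P_i=\pi^Mz_i$.

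Where $\pi\ne0$, the scheme $Y'$ is $E_\pi$. Where $\pi=0$, it is smooth over $S$ of the same relative dimension as $E$, by the Jacobian criterion and the inequality $M\ge2$. The locus $\pi=0$ in $Y'$ is the product of $\A^c$ with the locus $\pi=0$ in $W\cup L$. It has codimension $1$ in every fibre, because each fibre of $W\to S$ is flat over $X\times\A^1$ and $f\ne0$. So $E_\pi$ is dense in every fibre of $Y'$. In particular $\pi$ is not a zero divisor on $Y'$, so $Y'=Y$ over the neighbourhood. Thus $Y$ is smooth over $S$, and $Y_\pi$ is dense in every fibre.

Let $Y^\circ\subset Y$ be the preimage of the complement of $W\cap\{\pi=0\}$. Over this complement, the modifications of $E$ along $W\cup L$ and along $L$ agree. The modification along $L$ lies entirely over the complement, and it is an affine space over $S$, with coordinates $\pi$ and $\pi^{-M}(h,v,p)$. Proposition \ref{pr:criterion} applies, with the invariant function $\pi$.
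\end{proof}

\begin{theorem}\label{thm:homog}
For every reductive subgroup $G\subset\SL_N$, the variety $\SL_N/G$ has the homotopy extension property over $k$, and is $\A^1$-naive.
\end{theorem}
\begin{proof}
Let $H:X\times\A^1\to S$ be a homotopy on a smooth affine $X$. By Lemma \ref{lem:spray}, a homotopy is extendable if it is so on each connected component, since sprays can be composed. So assume $X$ is connected. Let $X\subset X'$ be a closed immersion, and let $a:X'\to S$ extend $H_0$. Regard $X$ and $X'$ as $S$-schemes by means of $a$.

Form $Y$ as in Construction \ref{con:mod}. The map $K(x,t)=(1,x,t)\in W\to Y$ is a homotopy over $S$, and $\Psi K=H$. By \eqref{eq:germ}, it starts at $(H_0,1,0,\iota(-,0),1)$, which lies in $E_\pi=Y_\pi$. Extend $\iota(-,0)$ to $\iota':X'\to\A^n$, and put $a'=(a,1,0,\iota',1):X'\to Y$. Then $a'$ extends $K_0$ and $\Psi a'=a$.

By Lemma \ref{lem:moddom} and Proposition \ref{pr:engine}, $K$ extends to a homotopy $K'$ on $X'$ starting at $a'$. Then $\Psi K'$ extends $H$ and starts at $a$. The last assertion follows from Proposition \ref{pr:excision}.
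\end{proof}

\subsection{The functor represented by $BG$}

\begin{lemma}\label{lem:fibre}
Let $\sh E\to\sh B$ be a faithful morphism of presheaves of groupoids on smooth affine schemes. For $b\in\sh B(X)$, write $\sh E_b$ for the fibre, a presheaf of sets on schemes over $X$. Suppose that for every $X$ and every $b\in\sh B(X\times\A^1)$, restriction to $0$ is an equivalence
\[ \Sing\sh E_b(X\times\A^1)\to\Sing\sh E_{b_0}(X). \]
Then for $b\in\sh B(X)$, the homotopy fibre of $\Sing\sh E(X)\to\Sing\sh B(X)$ over $b$ is $\Sing\sh E_b(X)$.
\end{lemma}
\begin{proof}
Let $\sh E^n(X)$ be the groupoid of pairs $(b,e)$ with $b\in\sh B(X)$ and $e\in\sh E_b(X\times\Delta^n)$. Contracting $\Delta^n$ shows that $\sh E=\sh E^0\to\sh E^n$ is an $\A^1$-homotopy equivalence. So $\sh E\to\sh E'=|\sh E^\bullet|$ becomes an equivalence after applying $\Sing$.

The homotopy fibre of $\sh E'(X\times\Delta^m)\to\sh B(X\times\Delta^m)$ over $b$ is $\Sing\sh E_b(X\times\Delta^m)$. By hypothesis and induction on $m$, restriction to a vertex is an equivalence on these fibres. Hence so is every simplicial operator. A map of simplicial spaces with this property keeps its homotopy fibres under realization \cite[Proposition 1.6]{Segal}.
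\end{proof}

\begin{construction}\label{con:stiefel}
Let $G$ be any linear algebraic group. Choose a Levi decomposition $G=R_u(G)\rtimes L$ and an embedding $L\subset\SL_n$. For $N>n$, put
\[ S_N=\SL_N/(L\times\SL_{N-n}). \]
This variety carries the $\SL_N$-equivariant $L$-torsor $\SL_N/\SL_{N-n}$. A map $X\to S_N$ is an isomorphism class of $L$-torsors equipped with maps $i:\sh V\to\OO^N$ and $p:\OO^N\to\sh V$ such that $pi=1$, where $\sh V$ is the associated bundle of rank $n$. Let $S_\infty$ be the colimit of the presheaves $S_N$.
\end{construction}

\begin{lemma}\label{lem:approx}
For smooth affine $X$, every $G$-torsor on $X$ comes from $S_\infty(X)$, and $\Sing S_\infty(X)\to\Sing BG(X)$ is an equivalence.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:fibre}, it suffices to show that the fibres of $S_\infty\to BL$ and of $BL\to BG$ have contractible $\Sing$ on affine schemes.

The fibre of $BL\to BG$ over $T$ is $T/L$. The lower central series of $R_u(G)$ presents this as a tower of torsors under vector bundles. Each stage induces a trivial Kan fibration on $\Sing$, since a section of such a torsor on a closed subscheme of an affine scheme extends.

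The fibre of $S_\infty\to BL$ consists of the pairs $(i,p)$, and it is nonempty since $\sh V$ is projective. A finite subcomplex of its $\Sing$ involves only finitely many coordinates. Choose a pair $(i_0,p_0)$ using later coordinates. The three linear homotopies
\[ (i,0;\,p,0)\sim(i,i_0;\,p,0)\sim(i,i_0;\,0,p_0)\sim(0,i_0;\,0,p_0) \]
contract the subcomplex to a point.
\end{proof}

\begin{theorem}\label{thm:main}
Let $G$ be a linear algebraic group over a field $k$ of characteristic $0$. Then $BG$ is $\A^1$-naive. For every smooth affine $X$, concordance is an equivalence relation on the $G$-torsors over $X$, and the classifying map induces a bijection
\[ \mathrm H^1_{\text{\rm\'et}}(X,G)/\text{\rm concordance}\;\cong\;[X,BG]_{\A^1}. \]
\end{theorem}
\begin{proof}
Each $\Sing S_N$ satisfies excision, by Theorem \ref{thm:homog}. Filtered colimits preserve homotopy cartesian squares. So $\Sing S_\infty$ satisfies excision, and by Lemma \ref{lem:approx} so does $\Sing BG$. Thus $BG$ is $\A^1$-naive, and
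\[ [X,BG]_{\A^1}=\pi_0\Sing BG(X)=\pi_0\Sing S_\infty(X). \]
Every class therefore comes from a torsor, and concordant torsors have the same class. Two torsors with the same class come from vertices in the same component of $\Sing S_N(X)$, for some $N$. This is a Kan complex by Lemma \ref{lem:kan}, so the vertices are joined by a single edge. That edge gives a concordance.
\end{proof}

\begin{corollary}
Let $X\subset X'$ be a closed immersion of smooth affine varieties. A $G$-torsor on $X$ extends to $X'$ if and only if its classifying map extends to $X'$ in $\sh H(k)$.
\end{corollary}
\begin{proof}
Suppose the classifying map extends. For large $N$, we can represent the torsor by $b:X\to S_N$ and the extended class by $a:X'\to S_N$, with a homotopy from $a|_X$ to $b$. Extend this homotopy by Theorem \ref{thm:homog} and evaluate at $1$. The converse is clear.
\end{proof}

\section{Sections of associated bundles}\label{sec:sections}

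Let $V$ be a representation of a linear algebraic group $G$, and let $U\subset V$ be a $G$-stable open subset whose complement has codimension at least $2$. For a $G$-torsor $T$ on a smooth affine $X$, the twist ${}^TU$ is open in a vector bundle on $X$. Write
\[ \Sec(X,T)=\Sing({}^TU)(X) \]
for the simplicial set of its sections. By Lemma \ref{lem:approx}, every torsor on a smooth affine scheme reduces to a Levi subgroup. In the proofs of the two propositions below we may therefore assume that $G$ is reductive.

\begin{proposition}\label{pr:secexc}
For every $T$, the presheaf $\Sec(-,T)$ satisfies excision on smooth affine schemes mapping to $X$.
\end{proposition}
\begin{proof}
The torsor is pulled back from some $S=S_N$, so we may take $T$ to be the equivariant torsor on $S$. Choose a representation $W$ and an equivariant polynomial map $P:V\to W$ with zero set $V-U$. Then
\[ U'=\{(v,\ell)\in V\times W^*:\ell(P(v))=1\} \]
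is an affine $G$-variety, and is a torsor under a vector bundle on $U$. So ${}^TU'\to{}^TU$ induces an equivalence on $\Sing$ over affine schemes. By Propositions \ref{pr:engine} and \ref{pr:excision}, it suffices to show that ${}^TU'$ is dominable. A torsor under a vector bundle on an affine scheme is a retract of a trivial bundle. It is thus enough to verify condition (2) of Definition \ref{def:dom} for ${}^TU$, with $S_0$ affine. We may assume $U\neq V$.

Let $y\in{}^TU$, and trivialize ${}^TV\cong\A^n_{S_0}$ over an affine neighbourhood $S_0$ of its image. Let $\bar Z\subset\PP^n_{S_0}$ be the twist of the projective closure of $V-U$. In the fibre over $k(y)$, the cone on $\bar Z$ with vertex $y$ is a proper closed subset. Choose $c\in k^n$ outside this cone, and shrink $S_0$ so that $c$ is a section of ${}^TU$. The set of $v\neq c$ such that the projective line through $c$ and $v$ misses $\bar Z$ is open. It contains a principal neighbourhood $\{h\ne0\}$ of $y$. Now
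\[ \rho(v,t)=c+t\,h(v)(v-c) \]
maps $\A^{n+1}_{S_0}$ into ${}^TU$, and $v\mapsto(v,1/h(v))$ is a section of $\rho$ near $y$.
\end{proof}

\subsection{Invariance under concordance}

The regluing in the next proof is a familiar device; compare \cite{Gille,FP}.

\begin{lemma}\label{lem:hens}
Let $G$ be reductive, and let $B$ be a noetherian henselian local $k$-algebra. For every $G$-torsor $\sh T$ on $\PP^1_B$, the restriction of $\sh T$ to $\A^1_B$ is pulled back from $B$.
\end{lemma}
\begin{proof}
Since the characteristic is $0$, the ring $B$ has a coefficient field $\kappa\supset k$. By Theorem \ref{thm:known}(1), the closed fibre of $\sh T$ is constant on each of the two standard affine lines in $\PP^1_\kappa$. After twisting $G_\kappa$ by the fibre at $1$, we may assume that it is trivial on both.

Let $y$ be a coordinate at infinity. The ring $B[[y]]$ is henselian with residue field $\kappa$, so $\sh T$ is trivial over it. Over $\kappa((y))$, this trivialization differs from a trivialization on $\A^1_\kappa$ by an element of $G(\kappa((y)))\subset G(B((y)))$. Use that element to reglue $\sh T$ at infinity \cite{MB}. The result $\sh T'$ agrees with $\sh T$ on $\A^1_B$ and is trivial on $\PP^1_\kappa$.

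Choose an embedding $G\subset\GL_n$. The vector bundle associated with $\sh T'$ is trivial on $\PP^1_\kappa$, and hence on $\PP^1_B$, because $\mathrm H^1(\PP^1,\OO)=0$. So $\sh T'$ is pulled back along a map $\PP^1_B\to\GL_n/G$. The target is affine, so the map factors through $\Spec B$.
\end{proof}

\begin{proposition}\label{pr:conc}
Let $X$ be smooth and affine, and let $\sh T$ be a $G$-torsor on $X\times\A^1$. Then restriction $\Sec(X\times\A^1,\sh T)\to\Sec(X,\sh T_0)$ is an equivalence.
\end{proposition}
\begin{proof}
Call $\sh T$ \emph{good} if the conclusion holds after every base change $X'\to X$ with $X'$ smooth and affine. A torsor pulled back from $X$ is good, by homotopy invariance of $\Sing$. Both sides satisfy Nisnevich descent in $X'$, by Proposition \ref{pr:secexc}, so goodness is Nisnevich local on $X$. By Lemma \ref{lem:hens}, every torsor that extends to $X\times\PP^1$ is therefore good. For such a torsor, translation shows that restriction to any section of $X\times\A^1\to X$ is an equivalence.

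Now let $\sh T$ be arbitrary, with $X$ connected. By Theorem \ref{thm:known}(1), there is $f\ne0$ such that $\sh T$ is constant on $X_f\times\A^1$. It remains to prove goodness near a closed point $x$ where $f$ vanishes. Choose $a:X\to S_N$ inducing $\sh T_0$, apply Lemma \ref{lem:pres}, and change base from $B$ to $A=\OO_{X,x}$. We obtain a Nisnevich square $(A[z]\to C_A,g)$, a map $\beta=(\gamma,q):\Spec C_A\to\SL_N\times X$, and a section $\delta$.

The element $\gamma$ identifies $q^*\sh T_0$ with the pullback of $\sh T_0$ from $\Spec A$. Where $g\ne0$, the torsor $q^*\sh T$ is isomorphic to $q^*\sh T_0$. So we may glue $q^*\sh T$ on $\Spec C_A\times\A^1$ to the pullback of $\sh T_0$ on $(\PP^1_A-\{g=0\})\times\A^1$. The result is a torsor $\sh T'$ on $\PP^1_A\times\A^1$, with coordinates $(z,t)$. Along $z=\delta(z)$ it is $\sh T$. Along $z=c$, where $c\in k$ is chosen so that $g(c)$ is a unit, it is constant. Spread these data out to an affine neighbourhood $X_0$ of $x$.

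For $X'$ over $X_0$, consider the restriction to $t=0$,
\[ \Sec(X'\times\A^1_z\times\A^1_t,\sh T')\to\Sec(X'\times\A^1_z,\sh T'|_{t=0}). \]
Both torsors extend to $\PP^1$ in the variable $z$. By the first paragraph, this map is equivalent to its restriction to $z=c$, and also to its restriction to $z=\delta(z)$. The first of these is an equivalence, so the second is too. Hence $\sh T$ is good over $X_0$.
\end{proof}

\begin{theorem}\label{thm:lift}
The quotient stack $[U/G]$ is $\A^1$-naive. If $T$ is a $G$-torsor on a smooth affine $X$, then ${}^TU\to X$ has a section if and only if the classifying map $X\to BG$ lifts to $[U/G]$ in $\sh H(k)$.
\end{theorem}
\begin{proof}
By Proposition \ref{pr:conc} and Lemma \ref{lem:fibre}, there is a homotopy fibre sequence
\[ \Sec(X,T)\to\Sing[U/G](X)\to\Sing BG(X) \]
over each $T$. The base satisfies excision by Theorem \ref{thm:main}, and the fibres do by Proposition \ref{pr:secexc}. So the total space does, and $[U/G]$ is $\A^1$-naive.

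A lift in $\sh H(k)$ is therefore represented by a vertex of $\Sing[U/G](X)$ lying over the component of $T$. Such a vertex exists if and only if the homotopy fibre $\Sec(X,T)$ is nonempty.
\end{proof}

\section{Generation of algebras}\label{sec:gen}

Let $A$ be a finite-dimensional $k$-algebra. As in \cite{FRW}, it need not be commutative or associative, and it may carry further multilinear operations, such as a unit or an involution. Let $G=\Aut(A)$, so that forms of $A$ correspond to $G$-torsors. Let $U_r\subset A^r$ be the open subset of generating $r$-tuples, and let $c_r$ be the codimension of its complement.

Generating $r$-tuples of the form ${}^TA$ are the sections of ${}^TU_r$. The quotient $B(r;A)=[U_r/G]$ represents forms of $A$ with $r$ generators \cite[\S\S3--4]{FRW}. For the unital algebra $A=k^n$, it is the scheme $B(r;\A^n)$ of \cite{SW}, and $c_r=r$. For $A=\Mat_n$, Burnside's theorem says that a non-generating tuple preserves a subspace of some dimension $0<i<n$ over $\bar k$. Such tuples have codimension at least $(r-1)i(n-i)$, so $c_r\ge(r-1)(n-1)$.

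\begin{theorem}\label{thm:gen}
Suppose $c_r\ge2$. A form of $A$ on a smooth affine variety $X$ can be generated by $r$ elements if and only if its classifying map $X\to BG$ lifts to $B(r;A)$ in $\sh H(k)$.
\end{theorem}
\begin{proof}
Apply Theorem \ref{thm:lift} to $U_r\subset A^r$.
\end{proof}

\begin{corollary}\label{cor:dim}
Let $X$ be a smooth affine variety that is a retract in $\sh H(k)$ of a smooth affine variety $X'$ of dimension $e$. If $c_r>\max(e,1)$, then every form of $A$ on $X$ can be generated by $r$ elements. In particular, every finite \'etale algebra of constant degree on $X$ can be generated by $\max(e,1)+1$ elements.
\end{corollary}
\begin{proof}
Let $i:X\to X'$ and $p:X'\to X$ be morphisms in $\sh H(k)$ such that $pi=1$, and let $\phi:X\to BG$ classify the form. By Theorem \ref{thm:main}, $\phi p$ is the class of a form on $X'$. Since $c_r>e$, a general $r$-tuple of sections generates that form \cite[\S6]{FRW}. So $\phi p$ lifts to $B(r;A)$, and hence so does $\phi=\phi pi$. Theorem \ref{thm:gen} applies.
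\end{proof}

\begin{corollary}\label{cor:az}
Let $R=k[x_1,\dots,x_d]$, or more generally let $\Spec R$ be smooth and $\A^1$-contractible. Every Azumaya $R$-algebra of degree at least $3$ is generated by two elements, and every one of degree $2$ is generated by three.
\end{corollary}
\begin{proof}
Take $X'=\Spec k$ in Corollary \ref{cor:dim}.
\end{proof}

\subsection{The example of Ojanguren and Sridharan}

\begin{example}
Let $D$ be a central division $k$-algebra of degree $n\ge2$. By \cite{OS}, there is a projective $D[x,y]$-module $P$ of rank $1$ that is not free. The Azumaya algebra $\sh A=\End(P)$ has fibre $D$ at the origin, and scaling the variables gives a concordance from $D[x,y]$ to $\sh A$. The two algebras are not isomorphic. If they were, Morita theory would make $P$ the tensor product of $D[x,y]$ with a line bundle on $\A^2$, and $P$ would be free. So concordance cannot be replaced by isomorphism in Theorem \ref{thm:main}, and Corollary \ref{cor:az} covers algebras that are not constant.

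Now let $k=\RR$, and let $D$ be Hamilton's quaternions. Suppose $\sh A$ had two generators. We could take them to have trace $0$. Then $\sh A$ would be a quotient of the Clifford algebra of a binary quadratic form over $\RR[x,y]$, and equal to it by comparison of ranks. The form would be nondegenerate, so of constant discriminant, and it would be definite at the origin. It would therefore come from a hermitian line bundle over $\CC[x,y]$. All of these are constant, so $\sh A$ would be constant, which it is not.

Thus $\sh A$ needs three generators, although its classifying map is homotopic to that of $D[x,y]$, which lifts to $B(2;\Mat_2)$. Here $c_2=1$. So the hypothesis of Theorem \ref{thm:gen} is needed, and the bound for degree $2$ in Corollary \ref{cor:az} is sharp.
\end{example}

In characteristic $p$, Theorem \ref{thm:known}(1) fails already for $\mathbb Z/p$, and Lemma \ref{lem:germ} fails with it. The statement of the main theorem still makes sense.

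\begin{question}
Is $BG$ an $\A^1$-naive presheaf for every smooth linear algebraic group $G$ over a field of positive characteristic?
\end{question}

\end{document}
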